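\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\D}{{\mathbb D}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\db}{\overline{\partial}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dist}{\operatorname{dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title[Holomorphic discs and nonnegative Ricci curvature]{HOLOMORPHIC DISCS IN COMPLETE K\"AHLER MANIFOLDS OF NONNEGATIVE RICCI CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf INTRODUCTION.}

We prove that the Kobayashi--Royden pseudometric of a complete Hodge manifold with nonnegative Ricci curvature vanishes identically. Nothing is assumed about the size of the curvature tensor, the injectivity radius or the volume growth. More precisely, every finite jet of a holomorphic curve is realised by discs of arbitrarily large radius (Theorem \ref{main}). The K\"ahler class need not be integral if the manifold is weakly pseudoconvex, or if its holomorphic sectional curvature is bounded above. We do not know whether the theorem holds when all three conditions fail.

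The problem comes from Yau's Schwarz lemma [Y78]. By that lemma, a holomorphic map from a complete K\"ahler manifold with $\Ric\geq 0$ is constant if the target has bisectional curvature at most $-1$. Royden [Ro80] replaced bisectional by holomorphic sectional curvature for K\"ahler targets, and [Y-Z19] treats Hermitian targets under an intermediate curvature condition. Is it enough that the target be Kobayashi hyperbolic? Our theorem answers this for the three classes of manifolds above (see \S 7).

The proof (see \S 3--6) rests on the second variation of a weighted area of discs, taken along a holomorphic frame normalised on the boundary. This method is not ours. It was developed in [D-G-X26], [O26] and [L-S-W-Z26], to construct rational curves and to prove Kobayashi's ampleness conjecture; see also [Q-T26] and the exposition [I26]. These results concern compact manifolds. The conclusion closest to ours is in [Z26]: on a compact K\"ahler manifold whose canonical bundle is nef and not big, the Kobayashi--Royden indicatrix is unbounded at every point.

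On a noncompact manifold there is a further difficulty. Discs with bounded area, and with boundary in a fixed compact set, might send long thin fingers to infinity, so that no extremal disc exists. We exclude this by adding to the functional the Green energy of the area measure, whose second variation is bounded above independently of the curvature (\S 3). In the Hodge case, sections of a line bundle that decay at infinity turn each finger into a bubble in projective space, and the Green energy forbids bubbles (\S 4).

\section{\bf R\'ESUM\'E.}

Soit $M$ une vari\'et\'e k\"ahl\'erienne compl\`ete \`a courbure de Ricci positive ou nulle. Supposons que sa m\'etrique soit de Hodge, ou que $M$ soit faiblement pseudoconvexe, ou encore que sa courbure sectionnelle holomorphe soit major\'ee. Nous montrons que tout jet de courbe de $M$ est r\'ealis\'e par des disques holomorphes de rayon arbitrairement grand. Toute application holomorphe de $M$ dans un espace hyperbolique est donc constante.

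\section{\bf DISCS AND THEIR GREEN ENERGY.}

Let $\D$ be the unit disc, $D(z,r)$ the disc of centre $z$ and radius $r$, and $D_z:=D(z,(1-|z|)/2)$. We put $dA:=dx\,dy/\pi$, and write $\oint$ for the mean over $\partial\D$. The Green function is normalised as
$$G(z,\zeta):=\log\Big|\frac{1-\bar\zeta z}{z-\zeta}\Big|^2 .$$
If $P$ denotes the Poisson integral, every $u$ smooth on $\overline\D$ satisfies
\begin{equation}\label{riesz}
\int_\D G(z,\zeta)\,u_{\zeta\bar\zeta}\,dA(\zeta)=P[u](z)-u(z).
\end{equation}
For a form $\eta=i\sum\eta_{j\bar k}\,dw_j\wedge d\bar w_k$ we set $|v|^2_\eta:=\sum\eta_{j\bar k}v_j\bar v_k$. A {\bf disc} in a complex manifold $N$ is a continuous map $\overline\D\to N$ which is holomorphic on $\D$.

\begin{definition} Let $(N,\eta)$ be a K\"ahler manifold, $f:\D\to N$ a holomorphic map, and $e:=|f'|^2_\eta$. Put $w(z):=1-|z|^2-\log|z|^2$. The {\bf area}, the {\bf weighted area} and the {\bf Green energy} of $f$ are
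$$A(f):=\int_\D e\,dA,\qquad T(f):=\int_\D w\,e\,dA,$$
$$E(f):=\iint_{\D\times\D}G(z,\zeta)\,e(z)\,e(\zeta)\,dA(z)\,dA(\zeta).$$
We add the subscript $\eta$ when the metric has to be specified.
\end{definition}

Both $A$ and $E$ are invariant under the automorphisms of $\D$. If $\varphi:\D\to\D$ is univalent, then $E(f\circ\varphi)\leq E(f)$, because the Green function increases with the domain. As $r\uparrow 1$, the values of $A,T,E$ on $z\mapsto f(rz)$ increase to their values on $f$.

\begin{lemma}\label{grad} Assume that $E(f)\leq a$, and that the holomorphic sectional curvature of $\eta$ is at most $b$ on $f(\D)$. Then
$$e(z)\leq \frac{C(a,b)}{(1-|z|)^2}\int_{D_z}e\,dA\qquad (z\in\D).$$
\end{lemma}

{\bf Proof:} The curvature bound gives $e_{z\bar z}\geq -C(b)e^2$. By Heinz's lemma ([M-S12, \S 4.3]), there is $\epsilon(b)>0$ such that, for $D(z,r)\subset\D$,
\begin{equation}\label{heinz}
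\int_{D(z,r)}e\,dA\leq\epsilon(b)\quad\Longrightarrow\quad e(z)\leq \frac{8}{r^2}\int_{D(z,r)}e\,dA.
\end{equation}
Take $r=\theta(1-|z|)$ with $\theta<1/4$. On $D(z,r)\times D(z,r)$ we have $G\geq 2\log\frac1{4\theta}$. Hence
$$2\log\frac1{4\theta}\cdot\Big(\int_{D(z,r)}e\,dA\Big)^2\leq a,$$
and (\ref{heinz}) applies for some $\theta=\theta(a,b)$. $\square$

\begin{lemma}\label{small} Let $(M,\omega)$ be a complete K\"ahler manifold and $x\in M$. There is $\epsilon_x>0$ such that every holomorphic $f:\D\to M$ with $f(0)=x$ and $A(f)\leq\epsilon_x$ maps $D(0,1/2)$ into the ball $B(x,1)$.
\end{lemma}

{\bf Proof:} Suppose the conclusion fails for a map of small area $\epsilon$. After rescaling, $f$ is defined on $D(0,2)$, it maps $\overline\D$ into $\overline B(x,1)$, and $f(\overline\D)$ contains a point $y$ at distance $1$ from $x$. The curvature is bounded on $\overline B(x,1)$, so (\ref{heinz}) gives $f(D(0,1/2))\subset B(x,C\sqrt\epsilon)$.

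By the Cauchy--Schwarz inequality, there are a radial segment crossing $\{1/2<|z|<2\}$ and a circle $\{|z|=s\}$, with $1<s<2$, whose images have length at most $C\sqrt\epsilon$. The image of this circle thus lies in $B(x,1/2)$. So $f|_{D(0,s)}$ is proper over $B(y,1/4)$ and passes through $y$. Lelong's inequality bounds its area from below, uniformly for $y\in\overline B(x,1)$. This is a contradiction if $\epsilon$ is small. $\square$

\medskip

To deform discs we use [F07, Theorem 1.2]: the graph of a disc $f$ in an $n$-dimensional manifold $N$ has an open neighbourhood in $\C\times N$ which is fibrewise biholomorphic to an open subset of a holomorphic vector bundle over a neighbourhood of $\overline\D$. This bundle is trivial, so we can write
$$f(z)=\Psi(z,y(z)).$$
Here $y$ is a disc in $\C^n$, and $\Psi$ is holomorphic near the graph of $y$ and locally biholomorphic in its second variable.

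A {\bf variation} of $f$ is a family $f_t(z)=\Psi(z,y(z)+u(z,t))$, where $u$ is holomorphic near $\overline\D\times\{0\}\subset\C^2$ and $u(z,0)=0$. Its {\bf field} is $v:=\partial_tf_t|_{t=0}$. For a functional $F$ with $F(f)$ finite, we put
$$\mathcal LF:=\limsup_{s\to 0}\ \frac1{s^2}\Big(\frac1{2\pi}\int_0^{2\pi}F(f_{se^{i\theta}})\,d\theta-F(f)\Big).$$
This equals $\partial_t\partial_{\bar t}F(f_t)|_{t=0}$ when $F(f_t)$ is smooth in $t$.

\begin{proposition}\label{levi} Let $f$ be a disc in $(N,\eta)$ with $A(f)$ and $E(f)$ finite. For every variation of $f$, with field $v$,
$$\mathcal LT\leq 2\oint|v|_\eta^2-\int_\D|v|^2_\eta\,dA,\qquad \mathcal LE\leq 2A(f)\,\max_{\partial\D}|v|_\eta^2 .$$
\end{proposition}

{\bf Proof:} Assume first that the family is holomorphic beyond $\partial\D$. We compute at an arbitrary $t$, with $v=\partial_tf_t$, $e=|f_t'|^2$ and $q:=\langle f_t',v\rangle$. Since $\eta$ is closed,
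$$e_{t\bar t}=(|v|^2)_{z\bar z},\qquad e_{\bar t}=q_{\bar z}.$$
We have $w(\zeta)=\int_\D G(z,\zeta)\,dA(z)+G(0,\zeta)$, so (\ref{riesz}) gives
$$T_{t\bar t}=2\oint|v|^2-\int_\D|v|^2dA-|v(0)|^2 .$$

Let $V$ be the Green potential of $e_{\bar t}$. It vanishes on $\partial\D$ and satisfies $-V_{z\bar z}=q_{\bar z}$. Integration by parts gives
$$\int e_{\bar t}\,\overline V\,dA=\int|V_z|^2dA=-\int q\,\overline{V_z}\,dA .$$
By Cauchy--Schwarz, this number is at most $\int|q|^2dA\leq\int e\,|v|^2dA$. Using (\ref{riesz}) again, we get
$$E_{t\bar t}=2\int e\,\big(P[|v|^2]-|v|^2\big)\,dA+2\int e_{\bar t}\,\overline V\,dA\leq 2\int e\,P[|v|^2]\,dA .$$
The last term is at most $2A(f_t)\max_{\partial\D}|v|^2$.

In general, apply this to the family $f_t(rz)$, with $r<1$. For a smooth function $h$, the mean of $h-h(0)$ on $\{|t|=s\}$ is at most $s^2\sup_{|t|\leq s}h_{t\bar t}$. Let $r\uparrow1$ in the two resulting inequalities, using monotone convergence and the uniform continuity of $\partial_tf_t(z)$. Then let $s\to0$. This uses the continuity of $A(f_t)$ in $t$, which holds because $|f_t'|^2\leq C(1+|y'|^2)$ and $y'\in L^2(\D)$. $\square$

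\begin{remark} The computation for $E$ is a version with boundary of the classical curvature formula for the Deligne pairing. Its useful feature is that the interior values of $v$ disappear from the estimate.
\end{remark}

\section{\bf CONFINING METRICS.}

From now on $(M,\omega)$ is a connected complete K\"ahler manifold of dimension $n$. Distances, and norms without a subscript, refer to $\omega$.

\begin{definition}\label{conf} Let $K\subset M$ be compact. A {\bf confining metric} for $K$ is a K\"ahler form $\eta$ on an open set $U\supset K$ such that:

{\bf (1)} $\eta\geq\omega$ on $U$, and $\eta\leq2\omega$ on $K$.

{\bf (2)} For each $a>0$, one compact subset of $U$ contains all the discs $f$ in $U$ with $f(\partial\D)\subset K$, $A_\eta(f)\leq a$ and $E_\eta(f)\leq a$.
\end{definition}

We shall construct such metrics under any one of the following conditions.

\smallskip

{\bf (H1)} $M$ has a Hermitian holomorphic line bundle $L$ whose curvature form $\Theta$ satisfies $c^{-1}\omega\leq\Theta\leq c\,\omega$ for some constant $c>0$.

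{\bf (H2)} $M$ has a continuous plurisubharmonic exhaustion function.

{\bf (H3)} The holomorphic sectional curvature of $\omega$ is bounded above.

\begin{example}\label{hodge} Suppose that $\omega$ is a {\bf Hodge} metric, meaning that a positive multiple of $\omega$ has integral periods. Then a positive multiple of $\omega$ is the curvature of a unitary connection on a line bundle. This curvature has type $(1,1)$, so the bundle is holomorphic, and (H1) holds. This covers all exact K\"ahler forms. By the Hurewicz theorem, it also applies to the universal cover of $M$ whenever the periods of $\omega$ on $\pi_2(M)$ form a discrete subgroup of $\R$.
\end{example}

The next lemma combines the $L^2$ estimates with Agmon's method [Ag82].

\begin{lemma}\label{sections} Assume (H1) and $\Ric\geq0$. For every $y\in M$, some positive power $L^k$ has a holomorphic section $s$ such that $s(y)\neq0$ and $|s|$ tends to zero at infinity.
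\end{lemma}

{\bf Proof:} Take $k$ large. The $L^2$ existence theorem on complete K\"ahler manifolds ([D82]), applied with a compactly supported weight having a logarithmic pole at $y$, gives an $L^2$ holomorphic section of $L^k$ which is nonzero at $y$. Let $\Pi$ be the orthogonal projection onto the $L^2$ holomorphic sections. By density, there is a smooth compactly supported section $\chi$ such that $s:=\Pi\chi$ is nonzero at $y$.

We may assume $k\Theta+\Ric\geq\omega$. Put $\mathcal D:=\db+\db^*$. The Bochner--Kodaira--Nakano inequality gives $\mathcal D^2\geq1$ on $L^k$-valued $(0,q)$-forms with $q\geq1$. Therefore
$$s=\chi-\mathcal D\beta,\qquad\text{where }\ \mathcal D^2\beta=\db\chi,\quad \db\beta=0,\quad\beta\in L^2 .$$
Let $\rho:=\dist(y,\cdot)$ and $\psi:=\gamma\min(\rho,j)$, with $\gamma,j>0$. This function is bounded and Lipschitz, so
$$\|e^\psi\beta\|^2\leq\|\mathcal D(e^\psi\beta)\|^2=\operatorname{Re}\langle\db\chi,e^{2\psi}\beta\rangle+\|[\mathcal D,e^\psi]\beta\|^2 .$$
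Moreover $|[\mathcal D,e^\psi]\beta|\leq C\gamma\,e^\psi|\beta|$. For a fixed small $\gamma$, it follows that $\|e^\psi\beta\|$ and $\|e^\psi\mathcal D\beta\|$ are bounded independently of $j$. Hence $\int_M|s|^2e^{2\gamma\rho}<\infty$.

The upper bound on $\Theta$ gives $\Delta|s|^2\geq-b^2|s|^2$ for some $b>0$. So $e^{bt}|s|^2$ is subharmonic on $M\times\R$, which has nonnegative Ricci curvature. By the mean value inequality of [L-S84], $|s(p)|^2$ is at most a constant times the mean of $|s|^2$ on $B(p,1)$. By Bishop--Gromov, this ball has volume at least $C^{-1}(2+\rho(p))^{-2n}$. Thus
$$|s|^2\leq C'(2+\rho)^{2n}e^{-2\gamma\rho}.\qquad\square$$

\begin{theorem}\label{confine} Assume $\Ric\geq0$ and one of (H1), (H2), (H3). Then every compact set $K\subset M$ has a confining metric.
\end{theorem}

{\bf Proof:} The conditions on $f$ in \ref{conf} {\bf (2)} are invariant under the automorphisms of $\D$. It is therefore enough to confine $f(0)$.

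Under (H2), take $(U,\eta)=(M,\omega)$ and apply the maximum principle.

Under (H3), take again $(U,\eta)=(M,\omega)$. The function $\dist(f,K)$ vanishes on $\partial\D$ and has Dirichlet integral at most $Ca$, so it is bounded in $L^2(\D)$. By \ref{grad}, it is uniformly Lipschitz on $D(0,1/2)$. Its value at $0$ is thus bounded.

Assume (H1). Apply \ref{sections} at finitely many points of $K$, and raise the sections to suitable powers. We get sections $s_0,\dots,s_N$ of a single $L^k$ such that $\sigma:=\sum|s_j|^2$ is positive on $K$ and tends to zero at infinity. Let $U:=\{\sigma>0\}$ and $\Phi:=[s_0:\dots:s_N]:U\to\PP^N$. Then
$$i\partial\db\log\sigma=\Phi^*\omega_{FS}-k\Theta\leq\Phi^*\omega_{FS}.$$
Put $\eta:=\omega+\kappa\,\Phi^*\omega_{FS}$, with $\kappa>0$ so small that $\eta\leq2\omega$ on $K$.

Let $f$ be as in \ref{conf} {\bf (2)}. The disc $\Phi\circ f$ in $\PP^N$ has area at most $a/\kappa$ and Green energy at most $a/\kappa^2$. By \ref{grad}, its derivative on $D(0,1/2)$ is bounded independently of $f$. Now apply (\ref{riesz}) on discs exhausting $\D$:
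$$\log\sigma(f(0))\geq\min_K\log\sigma-\int_\D\log\frac1{|z|^2}\ |(\Phi\circ f)'|^2_{FS}\,dA\geq-C .$$
Here we used the derivative bound on $D(0,1/2)$ and the area bound outside it. The set $\{\sigma\geq e^{-C}\}$ is a compact subset of $U$. $\square$

\section{\bf EXTREMAL DISCS.}

Fix an integer $m\geq1$ and a holomorphic germ $g:(\C,0)\to(M,x)$. Call a pair $(f,\lambda)$ {\bf admissible} if $\lambda\in\C$ and $f:\D\to M$ is a holomorphic map having the same $m$-jet at $0$ as $z\mapsto g(\lambda z)$. Throughout this section we assume:
\begin{equation}\label{bounded}
|\lambda|\leq1\ \text{ for every admissible pair }(f,\lambda).
\end{equation}

Fix $\Lambda\geq1$, and a K\"ahler form $\eta\geq\omega$ on an open set $U\ni x$. Let $\mathcal C$ be the set of admissible pairs for which $f(\D)$ is relatively compact in $U$. On $\mathcal C$ we consider the functional
$$J(f,\lambda):=T_\eta(f)+\frac1{4\Lambda}E_\eta(f)-\Lambda|\lambda|^2\ \geq\ -\Lambda .$$

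Let $\mathcal S$ consist of the zero map and of the univalent maps $\varphi:\D\to\D$ of the form $\varphi(z)=cz+O(z^{m+1})$. This is a semigroup, and it is compact by the theorems of Montel and Hurwitz. It acts on $\mathcal C$ by $(f,\lambda)\mapsto(f\circ\varphi,c\lambda)$.

\begin{definition} A pair in $\mathcal C$ is {\bf reduced} if no element of $\mathcal S$ decreases its value of $J$.
\end{definition}

By Fatou's lemma, $J(f\circ\varphi,c\lambda)$ is lower semicontinuous in $\varphi$. So every pair in $\mathcal C$ can be replaced by a reduced one without increasing $J$. We study reduced pairs by the classical method of boundary variations of conformal maps.

\begin{lemma}\label{reduced} Let $(f,\lambda)$ be reduced, and $e:=|f'|_\eta^2$. Then:

{\bf (1)} $T_\eta(f)\leq\Lambda$, $A_\eta(f)\leq\Lambda$ and $E_\eta(f)\leq4\Lambda^2$.

{\bf (2)} $\int_{D_z}e\,dA\leq C(m)\,\Lambda\,(1-|z|)$ for all $z\in\D$.

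{\bf (3)} $f$ extends to a $\frac12$-H\"older map on $\overline\D$. The H\"older constant depends only on $m$, on $\Lambda$, and on an upper bound for the holomorphic sectional curvature of $\eta$ on $f(\D)$.

{\bf (4)} $f(\partial\D)\subset\overline B(x,R)$, where $R$ depends only on $(M,\omega,x)$, $m$ and $\Lambda$. In particular, $R$ is independent of $U$ and $\eta$.
\end{lemma}

{\bf Proof:} {\bf (1)} Taking $\varphi=0$ gives $J(f,\lambda)\leq0$, whence the bounds on $T$ and $E$. Since $E(f\circ\varphi)\leq E(f)<\infty$, we also have
\begin{equation}\label{loss}
T(f)-T(f\circ\varphi)\leq\Lambda(1-|c|^2)\qquad(\varphi\in\mathcal S).
\end{equation}
Take $\varphi(z)=rz$. On $D(0,r)$ we have $w(z)-w(z/r)\geq-\log r^2\geq1-r^2$. So $\int_{D(0,r)}e\,dA\leq\Lambda$ for all $r<1$.

{\bf (2)} Let $\varphi\in\mathcal S$ be univalent. The weight $w$ is a decreasing function of $|z|$, and $|\varphi^{-1}(z)|\geq|z|$ by the Schwarz lemma. Hence $T(f\circ\varphi)\leq\int_{\varphi(\D)}w\,e\,dA$, and (\ref{loss}) gives
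\begin{equation}\label{omitted}
\int_{\D\setminus\varphi(\D)}w\,e\,dA\leq\Lambda(1-|c|^2).
\end{equation}

Fix $z_0\in\D$. By {\bf (1)}, we may assume that $h:=1-|z_0|$ is small in terms of $m$. Let $\zeta_1,\dots,\zeta_m$ be the products of $z_0/|z_0|$ by the $m$-th roots of unity. Let $\Omega$ be the complement in $\D$ of the closed discs $\overline D(\zeta_j,2h)$. It is simply connected. A Riemann map $\varphi:\D\to\Omega$ fixing $0$ commutes with the $m$-th roots of unity, and so belongs to $\mathcal S$.

The number $-\log|c|$ is the value at $0$ of the harmonic function on $\Omega$ with boundary values $-\log|z|$. On $\partial\Omega$ we have
$$-\log|z|\leq1-|z|^2\leq4h^2\sum_{j}\frac{1-|z|^2}{|z-\zeta_j|^2},$$
and the right side is harmonic. Thus $1-|c|^2\leq-2\log|c|\leq8mh^2$. Finally, $D_{z_0}$ is disjoint from $\Omega$, and $w\geq h/2$ on it. So (\ref{omitted}) gives $\int_{D_{z_0}}e\,dA\leq16m\Lambda h$.

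{\bf (3)} By \ref{grad}, {\bf (1)} and {\bf (2)}, we have $|f'|_\eta\leq C(1-|z|)^{-1/2}$. The H\"older bound follows by integration, as in the Hardy--Littlewood lemma. The extension exists because $f(\D)$ is relatively compact in $U$.

{\bf (4)} Put $\rho:=\dist(x,f)$. Since $\omega\leq\eta$, we have $|\nabla\rho|^2\leq Ce$. By {\bf (1)}, the area of $f|_{D(0,r)}$ is at most $\Lambda/\log(1/r^2)$. So \ref{small} provides $r_0\in(0,1/2)$, depending only on $\epsilon_x$ and $\Lambda$, such that $\rho\leq1$ on $D(0,r_0)$. By the Poincar\'e inequality, the mean of $\rho$ on $D_0=D(0,1/2)$ is at most $1+C\sqrt\Lambda/r_0$.

Given $\zeta\in\partial\D$, put $z_j:=(1-(3/4)^j)\zeta$ for $j\geq 0$. The discs $D_{z_j}$ and $D_{z_{j+1}}$ overlap in a fixed proportion of their areas. By {\bf (2)} and the Poincar\'e inequality, the means of $\rho$ on them differ by at most $C(m)\sqrt\Lambda\,(3/4)^{j/2}$. These means tend to $\rho(\zeta)$, by {\bf (3)}. Summing over $j$ gives the bound. $\square$

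\begin{proposition}\label{exist} Assume that $(U,\eta)$ is a confining metric for a compact set $K\supset\overline B(x,R)$. Then $J$ attains its minimum on $\mathcal C$ at a pair $(f,\lambda)$ such that $f$ is a disc in $U$, with $f(\partial\D)\subset K$, $A_\eta(f)\leq\Lambda$ and $E_\eta(f)<\infty$.
\end{proposition}

{\bf Proof:} Take a minimising sequence of reduced pairs. By \ref{reduced} and \ref{conf} {\bf (2)}, the maps are discs lying in one compact subset of $U$. The curvature of $\eta$ is bounded there, so they are uniformly H\"older on $\overline\D$. Along a subsequence, the discs converge uniformly and the numbers $\lambda$ converge. The limit pair lies in $\mathcal C$, and Fatou's lemma gives the remaining assertions. $\square$

\section{\bf THE VANISHING THEOREM.}

\begin{theorem}\label{main} Let $(M,\omega)$ be a connected complete K\"ahler manifold with $\Ric\geq0$. Assume that $M$, or one of its covering spaces, satisfies one of the conditions (H1), (H2), (H3).

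Then, for every holomorphic germ $g:(\C,0)\to M$, every $m\geq1$ and every $r>0$, there is a holomorphic map $D(0,r)\to M$ with the same $m$-jet at $0$ as $g$.
\end{theorem}

We first show that an extremal disc has large weighted area.

\begin{lemma}\label{key} Assume $\Ric\geq0$. The minimising pair of \ref{exist} satisfies $\Lambda|\lambda|^2\leq C_0\,T_\eta(f)$, where $C_0$ depends only on $n$ and $m$.
\end{lemma}

{\bf Proof:} Let $f_t$ be a variation of $f$, with field $v$, such that the pairs $(f_t,\lambda+\mu t)$ are admissible for some $\mu\in\C$. Minimality gives
$$0\leq\mathcal LT+\frac1{4\Lambda}\mathcal LE-\Lambda|\mu|^2 .$$
We have $\eta\geq\omega$ on $U$, $\eta\leq2\omega$ on $f(\partial\D)$, and $A_\eta(f)\leq\Lambda$. So \ref{levi} yields the following inequality, in which only $\omega$ appears:
\begin{equation}\label{stab}
\int_\D|v|^2dA+\Lambda|\mu|^2\leq5\max_{\partial\D}|v|^2 .
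\end{equation}

{\it The frame.} Write $f=\Psi(z,y(z))$ as in \S 3. The derivative of $\Psi$ in its second variable trivialises $f^*T_M$ over $\overline\D$. In this trivialisation $|u|^2=u^*H_0u$, for a continuous positive definite matrix $H_0$. Choose a Hermitian matrix $S$ of trigonometric polynomials with $S\leq H_0\leq2S$ on $\partial\D$. By the matrix Fej\'er--Riesz theorem ([R68]), we have $S=Q^*Q$ on $\partial\D$, where $Q$ is a polynomial matrix invertible on $\overline\D$.

The columns of $Q^{-1}$ form a holomorphic frame $\xi_1,\dots,\xi_n$ of $f^*T_M$. Its Gram matrix $H$ satisfies $I\leq H\leq2I$ on $\partial\D$. Since
$$i\partial\db\log\det H=-f^*\Ric\leq0,$$
the minimum principle gives $\det H\geq1$ on $\D$. With $\tau:=\operatorname{tr}H$, the smallest eigenvalue of $H$ is therefore at least $\tau^{1-n}$.

{\it Variations fixing the jet.} The variation which is linear in $t$ and has field $z^{m+1}\xi_j$ does not change the $m$-jet at $0$. Apply (\ref{stab}) with $\mu=0$, and sum over $j$:
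$$\int_\D|z|^{2m+2}\,\tau\,dA\leq10n .$$
Write $f'=\sum a_j\xi_j$, with $a=(a_j):\D\to\C^n$ holomorphic. Then $|a|^2\leq\tau^{n-1}|f'|^2$. On the annulus $W:=\{1/2<|z|<3/4\}$, H\"older's inequality gives
$$\int_W|a|^{2/n}dA\leq\Big(\int_W\tau\,dA\Big)^{1-1/n}\Big(\int_W|f'|^2dA\Big)^{1/n}\leq C(n,m)\,T_\eta(f)^{1/n}.$$
The function $|a|^{2/n}$ is subharmonic, so $|a|^2\leq C(n,m)\,T_\eta(f)$ on the circle $|z|=5/8$. Denote by $[\ \cdot\ ]_m$ the Taylor polynomial of degree $m$ at $z=0$, and put $p:=[za]_m$. By Cauchy's estimates, the section $v:=\sum p_j\xi_j$ satisfies
$$\max_{\partial\D}|v|^2\leq C(n,m)\,T_\eta(f),\qquad v-zf'=O(z^{m+1}).$$

{\it A variation dilating the jet.} Let $u_0:=Q^{-1}p$ be the coordinate vector of $v$. For $(z,t)$ near $(0,0)$, define $y_t(z)$, close to $y(z)$, by $\Psi(z,y_t(z))=f((1+t)z)$. Put
$$u(z,t):=tu_0(z)+[\,y_t-y-tu_0\,]_m(z).$$
This function is holomorphic near $\overline\D\times\{0\}$, so it defines a variation $f_t$. By construction, $f_t$ has the $m$-jet of $f((1+t)z)$. Hence $(f_t,\lambda+\lambda t)$ is admissible.

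Now $\partial_ty_t|_{t=0}$ is the coordinate vector of $zf'$, which agrees with $u_0$ to order $m$. So the field of this variation is $v$. Inequality (\ref{stab}), with $\mu=\lambda$, proves the lemma. $\square$

\medskip

{\bf Proof of \ref{main}:} Germs lift to covering spaces, so we may assume that $M$ itself satisfies one of the three conditions. Let $\ell>0$ be the supremum of $|\lambda|$ over all admissible pairs. If $(f,\lambda)$ is admissible and $\lambda\neq 0$, then $f(z/\lambda)$ is defined on $D(0,|\lambda|)$ and has the $m$-jet of $g$. So we must show that $\ell=\infty$. Suppose not. Replacing $g(z)$ by $g(\ell z)$, we may assume $\ell=1$, so that (\ref{bounded}) holds.

We now make our choices in the following order. Put $\epsilon:=1/(2+2C_0)$. Choose an admissible pair $(f_1,\lambda_1)$ with $|\lambda_1|^2>1-\epsilon$. After a dilation, we may assume that $f_1$ is holomorphic near $\overline\D$. Put
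$$C_1:=2T_\omega(f_1)+E_\omega(f_1),$$
and fix $\Lambda\geq1$ with $\Lambda>2(1+C_0)C_1$. This determines the radius $R$ of \ref{reduced} {\bf (4)}. Finally, choose by \ref{confine} a confining metric $(U,\eta)$ for $K:=\overline B(x,R)\cup f_1(\overline\D)$.

Let $(f,\lambda)$ be the minimising pair of \ref{exist}. Since $\eta\leq2\omega$ on $K$,
$$T_\eta(f)-\Lambda|\lambda|^2\leq J(f_1,\lambda_1)\leq C_1-(1-\epsilon)\Lambda .$$
As $|\lambda|\leq1$ and $T_\eta(f)\geq0$, we deduce that
$$T_\eta(f)\leq C_1+\epsilon\Lambda,\qquad\Lambda|\lambda|^2\geq(1-\epsilon)\Lambda-C_1 .$$
By \ref{key}, $(1-\epsilon)\Lambda-C_1\leq C_0(C_1+\epsilon\Lambda)$. This means $\Lambda/2\leq(1+C_0)C_1$, contrary to the choice of $\Lambda$. $\square$

\begin{corollary}\label{kob} If $M$ is as in \ref{main}, its Kobayashi--Royden pseudometric $k_M$ and its Kobayashi pseudodistance $d_M$ vanish identically.
\end{corollary}

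{\bf Proof:} The vanishing of $k_M$ is the case $m=1$ of the theorem. By [Ro71], $d_M$ is the integrated form of $k_M$. $\square$

\medskip

Conditions (H1)--(H3) were used only through \ref{confine}. Note also that our discs are not shown to converge as $r\to\infty$. Two questions thus remain open.

\begin{question} Do confining metrics exist on every complete K\"ahler manifold with $\Ric\geq0$? Can the discs of \ref{main} be replaced by entire curves?
\end{question}

\section{\bf LIOUVILLE THEOREMS.}

We return to the problem stated in the introduction.

\begin{theorem}\label{liouville} Let $M$ be as in \ref{main}. Every holomorphic map from $M$ to a Kobayashi hyperbolic complex space $Y$ is constant. This applies in particular when $Y$ is:

{\bf (1)} a Hermitian manifold, not necessarily K\"ahler or complete, with holomorphic sectional curvature at most $-1$;

{\bf (2)} the complement of $2N+1$ hyperplanes in general position in $\PP^N$.
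\end{theorem}

{\bf Proof:} Holomorphic maps do not increase the Kobayashi pseudodistance, so the first assertion follows from \ref{kob}. The manifolds in {\bf (1)} are hyperbolic by the Ahlfors--Schwarz lemma ([K98, \S 3.7]), and those in {\bf (2)} by [G77]. $\square$

\medskip

For two large classes of manifolds, no condition on the metric is needed beyond completeness and the Ricci bound.

\begin{corollary} Let $M$ be a connected complex manifold which is Stein, or whose second homotopy group is a torsion group. If $k_M$ is nonzero on a single tangent vector, then $M$ carries no complete K\"ahler metric with nonnegative Ricci curvature.
\end{corollary}

{\bf Proof:} A Stein manifold satisfies (H2). In the second case, every K\"ahler form has zero periods on $\pi_2(M)$, so the universal cover satisfies (H1) by \ref{hodge}. Apply \ref{kob}. $\square$

\section{\bf BIBLIOGRAPHY}

[Ag82] S. Agmon. Lectures on Exponential Decay of Solutions of Second-Order Elliptic Equations. Math. Notes 29, Princeton Univ. Press (1982).

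[D82] J.-P. Demailly. Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete. Ann. Sci. \'Ec. Norm. Sup. 15 (1982), 457--511.

[D-G-X26] Y.-H. Du, B. Guo, S.-Y. Xie. Analytic Construction of Rational Curves on Fano Manifolds. arXiv:2609.11612.

[F07] F. Forstneri\v c. Manifolds of holomorphic mappings from strongly pseudoconvex domains. Asian J. Math. 11 (2007), 113--126.

[G77] M. Green. The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $\PP_n$, and related results. Proc. Amer. Math. Soc. 66 (1977), 109--113.

[I26] M. Iwai. An exposition of Kobayashi's canonical ampleness conjecture. arXiv:2611.35597.

[K98] S. Kobayashi. Hyperbolic Complex Spaces. Grundlehren 318, Springer (1998).

[L-S84] P. Li, R. Schoen. $L^p$ and mean value properties of subharmonic functions on Riemannian manifolds. Acta Math. 153 (1984), 279--301.

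[L-S-W-Z26] Y. Li, H. Sun, Z. Wang, X. Zhou. Disc functionals and rational curves. arXiv:2611.30833.

[M-S12] D. McDuff, D. Salamon. $J$-holomorphic Curves and Symplectic Topology, 2nd ed. AMS Colloq. Publ. 52 (2012).

[O26] OpenAI. Canonical ampleness of compact hyperbolic K\"ahler manifolds. Preprint (September 2026), github.com/openai/math.

[Q-T26] X. Qin, Y. Tian. Hyperbolicity, Canonical Ampleness, and Compact Complex Spaces of General Type. arXiv:2611.41453.

[R68] M. Rosenblum. Vectorial Toeplitz operators and the Fej\'er--Riesz theorem. J. Math. Anal. Appl. 23 (1968), 139--147.

[Ro71] H. L. Royden. Remarks on the Kobayashi metric. Lecture Notes in Math. 185, Springer (1971), 125--137.

[Ro80] H. L. Royden. The Ahlfors--Schwarz lemma in several complex variables. Comment. Math. Helv. 55 (1980), 547--558.

[Y78] S.-T. Yau. A general Schwarz lemma for K\"ahler manifolds. Amer. J. Math. 100 (1978), 197--203.

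[Y-Z19] X. Yang, F. Zheng. On real bisectional curvature for Hermitian manifolds. Trans. Amer. Math. Soc. 371 (2019), 2703--2718.

[Z26] S. Zhang. Remark on Kobayashi's conjecture: a volume Schwarz lemma. arXiv:2611.26524.

\end{document}
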